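# The entropic Berry–Esseen theorem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z_n$ be the normalized sum of $n$ independent copies of an isotropic random vector $X\in\mathbb R^d$, and let $D$ be relative entropy with respect to the standard Gaussian law. We prove
$$D(Z_n)\le \frac{CN}{n}\big(\mathbb E|X|^4+D(X)^2\big),$$
where $C$ is absolute and $N$ is the constant in Cramér's condition. No Poincaré inequality, log-concavity or Gaussian component is assumed. The bound is optimal jointly in its parameters. We also identify the leading Edgeworth term uniformly in the dimension, and prove a dimension-free Berry–Esseen theorem for Fisher information. The main tool is an analogue of de Bruijn's identity for random walks.

## 1. Introduction

Throughout, $X\in\mathbb R^d$ has law $\mu$ and is isotropic: $\mathbb EX=0$ and $\mathbb EXX^T=\mathrm{Id}$. Let $X_1,X_2,\dots$ be independent copies, $S_n=X_1+\dots+X_n$ and $Z_n=S_n/\sqrt n$. Let $G$ be an independent standard Gaussian vector, with law $\gamma$ and density $\varphi$. For an isotropic $Z$ with density $p$, put
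$$D(Z)=\int p\log\frac p\varphi,\qquad I(Z)=\int p\,\Big|\nabla\log\frac p\varphi\Big|^2 .$$
Unless stated otherwise, $C$ and $c$ are positive absolute constants.

### Previous results

Barron [3] proved that $D(Z_n)\to0$ if $D(X)<\infty$. The rate $O(1/n)$ was obtained under a Poincaré inequality in [1, 12]. Bobkov, Chistyakov and Götze [5] showed that moments suffice. For a fixed law on the line with finite fourth moment,
$$D(Z_n)=\frac{(\mathbb EX^3)^2}{12n}+o\Big(\frac1{n\log n}\Big).$$
Their remainder for $d\ge2$ is $o((\log n)^{(d-4)/2}/n)$, and it is not uniform in the law or the dimension. For $d=1$ they later proved $D(Z_n)\le Ce^{62D(X)}\mathbb EX^4/n$ [6], and an expansion of $I(Z_n)$ [7].

The entropy bounds with explicit dimension dependence that we know of need additional structure, such as a Poincaré inequality, a Stein kernel, log-concavity or a Gaussian component [8, 9, 10, 14, 19]. For example, [19] gives $2dC_PD(X)/n$ for large $n$, where $C_P$ is the Poincaré constant. Maitre [14] gives $Cd/n$ for log-concave laws. Pointwise density approximations under exponential moment conditions appear in [20].

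Under moment conditions alone, sharp dimension-free bounds were recently found for weaker distances. The bound $C(\mathbb E|X|^4/n)^{1/2}$ holds for the Wasserstein distance $W_2$ (Fang, Su, Wang and Wang [11], after Bonis [8]) and for convex sets (Zhilova [17]; see also Ling [18]).

### New results

Let $\hat\mu$ be the characteristic function of $X$, and define
$$N=\Big(1-\sup_{|\omega|\ge1}|\hat\mu(\omega)|^2\Big)^{-1},\qquad \beta_n=\mathbb E\big[|X|^2\min(|X|^2,n)\big]\le \mathbb E|X|^4 .$$
The Cramér constant $N$ is controlled by the one-dimensional marginals. We show in Section 2 that
$$N\le C\sup_{|\theta|=1}e^{2D(\theta\cdot X)}\le Ce^{2D(X)}.\tag{1.1}$$

**Theorem 1.** Suppose $D(X)<\infty$. For all $d,n\ge1$,
$$D(Z_n)\le \frac{CN}{n}\big(\beta_n+D(X)^2\big).$$
If $n\ge48N\,D(X)$, then $D(X)$ may be replaced by $d\log N$ on the right.

Here are three consequences.

* If $N$ stays bounded, the entropic central limit theorem holds in growing dimension as soon as $\mathbb E|X|^4+D(X)=o(n)$. If $\mathbb E|X|^4$ and $D(X)$ are $O(d^2)$, Pinsker's inequality gives the error $O(d/\sqrt n)$ over **all Borel sets**. Heavy tails and disconnected supports are allowed.
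* By (1.1), $D(Z_n)\le Ce^{2D(X)}(\mathbb E|X|^4+D(X)^2)/n$ in every dimension. The exponent $2$ is optimal.
* Since $\beta_n/n\to0$, the theorem is a quantitative form of Barron's theorem under a second moment only.

Next we obtain the leading term of [5] uniformly in the dimension. Let $T=\mathbb EX^{\otimes3}$, and let $\|T\|^2$ be the sum of its squared entries.

**Theorem 2.** Let $d$ and the law of $X$ depend on $n$, and put $\beta=\mathbb E|X|^4$. Suppose that, as $n\to\infty$,
$$N=O(1),\qquad \beta+D(X)=o(n),\qquad \mathbb E\big[|X|^4\min(1,|X|^2/n)\big]=o(\beta).$$
Then
$$D(Z_n)=\frac{\|T\|^2}{12n}+o\Big(\frac\beta n\Big).$$

The hypotheses hold, in particular, for any fixed law with finite entropy and finite fourth moment.

**Theorem 3.** Suppose $X$ has a finite Fisher information matrix $J=\int\nabla p\,\nabla p^T/p$. For all $d,n\ge1$,
$$I(Z_n)\le\frac{22}{n}\,\mathbb E\langle JX,X\rangle^2 .$$

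Finally, Theorem 1 is sharp.

**Theorem 4.** There is an absolute constant $C_1$ such that, for all $d\ge1$, $K\ge C_1$, $B\ge C_1d^2$ and $\Delta\ge C_1d\log K$,
$$cK(B+\Delta^2)\le\sup\big\{nD(Z_n):\ n\ge1,\ N\le K,\ \mathbb E|X|^4\le B,\ D(X)\le\Delta\big\}\le CK(B+\Delta^2).$$

Thus the general rate is $d^2/n$. The better rate $d/n$ of [14] for log-concave laws does not extend to this generality. We treat only identically distributed summands, and only the first Edgeworth term.

### Method

Along the Ornstein–Uhlenbeck flow, de Bruijn's identity says that entropy production equals Fisher information. We show that the entropy produced by adding *one summand* controls a truncated Fisher information of $Z_n$, up to an error of order $\beta_n/n^2$ (Section 3). An exchange argument bounds the entropy of $Z_n$ after Gaussian smoothing (Section 4). An interpolation in the spirit of the Otto–Villani HWI inequality [15] combines the two (Section 5). The result is a discrete Riccati inequality for $n\mapsto D(Z_n)$, which forces decay at rate $1/n$.

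## 2. Preliminaries

Write $D_n=D(Z_n)$, and $h$ for differential entropy. Then $h(S_n)=\frac d2\log(2\pi en)-D_n$. The entropy power inequality gives $D_n\le D_1$. The score of a vector $V$ with density $q$ is $\rho_V=\nabla\log q(V)$. For independent $V,V'$ we have $\rho_{V+V'}=\mathbb E[\rho_V\mid V+V']$.

Let $X',X_i'$ be further independent copies of $X$. Put $Y=X'-X$ and $Y_i=X_i'-X_i$. Since $\mathbb EYY^T=2\,\mathrm{Id}$, Bessel's inequality gives
$$|\mathbb E[YR]|^2\le2\,\mathbb ER^2\tag{2.1}$$
for every real random variable $R$. Also
$$\mathbb E\big[|Y|^2\min(|Y|^2,n)\big]\le32\beta_n,\qquad \beta_n\ge\tfrac14d\min(d,n).\tag{2.2}$$
The first bound uses $|Y|\le2\max(|X|,|X'|)$. The second uses $\mathbb E[|X|^2;|X|^2\ge d/2]\ge d/2$.

**Cramér's condition.** Let $m(\omega)=1-|\hat\mu(\omega)|^2=\mathbb E(1-\cos Y\cdot\omega)$. For integers $k$ we have $m(k\omega)\le k^2m(\omega)$. Taking $k=\lceil1/|\omega|\rceil$ gives
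$$m(\omega)\ge\frac{\min(1,|\omega|^2)}{4N}.\tag{2.3}$$

To prove (1.1), let $\omega=\lambda\theta$ with $|\theta|=1$ and $\lambda\ge1$. Write $\omega\cdot X-\arg\hat\mu(\omega)=\vartheta+2\pi k$, with $|\vartheta|\le\pi$ and $k$ a random integer. Then $\mathbb E\vartheta^2\le C(1-|\hat\mu(\omega)|)\le Cm(\omega)$. Also $\operatorname{Var}k\le C\lambda^2$, so the Shannon entropy $H(k)$ is at most $\log\lambda+C$. Hence
$$h(\theta\cdot X)+\log\lambda\le h(\vartheta)+H(k)\le\tfrac12\log m(\omega)+\log\lambda+C.$$
This is the first inequality in (1.1). The second is data processing.

**Truncation at level $n$.** Put $\bar x=x\mathbf 1_{\{|x|^2\le n\}}$, $X^\flat=\bar X-\mathbb E\bar X$ and $X^\sharp=X-X^\flat$. The second-moment matrices of $\bar X$ and $X^\flat$ are at most $\mathrm{Id}$, and
$$|X^\flat|\le2\sqrt n,\qquad \mathbb E|\bar X|^4+\mathbb E|X^\flat|^4\le17\beta_n,\qquad \mathbb E|X^\sharp|^2\le\mathbb E[|X|^2;|X|^2>n]\le\frac{\beta_n}n.\tag{2.4}$$
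We use the same superscripts for the corresponding sums.

**The Ornstein–Uhlenbeck semigroup.** Let $\Phi(x)=x\log x-x+1$. Note that $\Phi(a^2)-(a-1)^2=2a\Phi(a)\ge0$ for $a\ge0$. For $F\ge0$ put
$$\mathcal D(F)=\int\Phi(F)\,d\gamma,\qquad \mathcal I(F)=\int\frac{|\nabla F|^2}F\,d\gamma .$$
Let $P_t$ be the Ornstein–Uhlenbeck semigroup. If $Z$ has density $F$ with respect to $\gamma$, then $Z^t=e^{-t}Z+\sqrt{1-e^{-2t}}\,G$ has density $P_tF$. We use the standard facts [2]
$$\mathcal D(F)-\mathcal D(P_tF)=\int_0^t\mathcal I(P_sF)\,ds,\qquad \mathcal I(P_tF)\le e^{-2t}\mathcal I(F),\qquad D(Z^t)=\int_t^\infty I(Z^s)\,ds.\tag{2.5}$$
The norms of $L^2(\gamma)$ and $L^2(dx)$ are written $\|\cdot\|_\gamma$ and $\|\cdot\|_2$.

## 3. A de Bruijn inequality for random walks

Assume $D_1<\infty$. Let $f_n\ge0$ be the square root of the density of $Z_n$ with respect to $\gamma$. Define
$$\delta_n=\inf_{g\in H^1(\gamma)}\Big\{\|f_n-g\|_\gamma^2+\frac1n\|\nabla g\|_\gamma^2\Big\}.$$
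This is a truncated version of $I(Z_n)/(4n)$. Taking $g=0$ shows that $\delta_n\le1$.

**Proposition 5.** For every $n\ge1$,
$$\delta_n\le CN\big(D_n-D_{n+1}+C\beta_n/n^2\big).$$

*Proof.* Let $u$ be the square root of the Lebesgue density of $S_n$. Let $\psi$ be its unitary Fourier transform, with kernel $e^{-i\omega\cdot s}$. Put
$$\mathcal E=\int\operatorname{Var}\big(u(s-X)\big)\,ds=\int m(\omega)|\psi(\omega)|^2\,d\omega .$$

**Step 1: entropy production controls $\mathcal E$.** We claim that
$$\mathcal E-\frac d{4n}\le3(D_n-D_{n+1})+\frac{C\beta_n}{n^2}.\tag{3.1}$$

Let $r\ge0$ and $|w|\le1$, and put $r_0=(1-w/2)^{-1}=e^{w/2}+O(w^2)$. Then
$$\Phi(r^2)=w(r^2-1)-(e^w-1-w)+e^w\Phi(r^2e^{-w}),$$
$$e^w\Phi(r^2e^{-w})\ge(r-e^{w/2})^2\ge\tfrac13(1-\tfrac w2)(r-r_0)^2-Cw^4,$$
$$(1-\tfrac w2)(r-r_0)^2=(r-1)^2-\tfrac w2(r^2-1)+\frac{w^2}{4-2w}.$$
Combining these and expanding in $w$ gives
$$\Phi(r^2)\ge\tfrac13(r-1)^2+\tfrac56w(r^2-1)-\tfrac5{12}w^2-\tfrac18w^3-Cw^4.\tag{3.2}$$

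Let $P$ be the law of $(X_{n+1},S_{n+1})$, and $Q$ the law of the independent pair $(X',S_{n+1})$. Then $dP/dQ=r^2$, where $r(x,s)=u(s-x)/(\mathbb Eu(s-X)^2)^{1/2}$. Therefore
$$\mathbb E_Q\Phi(r^2)=h(S_{n+1})-h(S_n)\le D_n-D_{n+1}+\frac d{2n},\qquad \mathbb E_Q(r-1)^2\ge\mathcal E.\tag{3.3}$$

Let $w(x,s)$ be $\bar x\cdot s/n$ clipped to $[-1,1]$. Write $\bar x\cdot s/n=a+b$, where

* under $Q$: $a=\bar X'\cdot S_{n+1}^\flat/n$ and $b=\bar X'\cdot S_{n+1}^\sharp/n$;
* under $P$: $a=\bar X_{n+1}\cdot S_n^\flat/n$ and $b=(\bar X_{n+1}\cdot S_n^\sharp+|\bar X_{n+1}|^2)/n$.

In both cases (2.4) gives $\mathbb Eb^2\le C\beta_n/n^2$. With $k=n+1$ or $k=n$ respectively, it also gives
$$\mathbb Ea^4\le n^{-4}\big(3k^2\mathbb E|\bar X|^4+k\,\mathbb E(\bar X'\cdot X^\flat)^4\big)\le n^{-4}(3k^2+4kn)\,\mathbb E|\bar X|^4\le\frac{C\beta_n}{n^2},$$
$$|\mathbb Ea^3|\le \frac{k}{2n^3}\,\mathbb E\big[(\bar X'\cdot X^\flat)^2(|\bar X'|^2+|X^\flat|^2)\big]\le\frac{C\beta_n}{n^2}.$$
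Considering separately the cases $\max(|a|,|b|)\le\frac12$ and $\max(|a|,|b|)>\frac12$, we see that
$$|w-(a+b)|+|w^3-a^3|+w^4\le C(a^4+b^2).$$
Finally,
$$\mathbb E_P(a+b)=\frac{\mathbb E|\bar X|^2}n\ge \frac dn-\frac{\beta_n}{n^2},\qquad\mathbb E_Q(a+b)=0,\qquad\mathbb E_Q(a+b)^2\le\frac{(n+1)d}{n^2}.$$
Since $d\le4\beta_n$, it follows that
$$\mathbb E_Q[w(r^2-1)]\ge\frac dn-\frac{C\beta_n}{n^2},\qquad \mathbb E_Qw^2\le\frac dn+\frac{C\beta_n}{n^2},\qquad |\mathbb E_Qw^3|+\mathbb E_Qw^4\le\frac{C\beta_n}{n^2}.$$
Integrating (3.2) against $Q$ and using (3.3) proves (3.1).

**Step 2: completing a square in Fourier space.** Since $S_n$ has covariance $n\,\mathrm{Id}$, we have $\psi\in H^1(\mathbb R^d)$ and $\|\partial_y\psi\|_2^2=n|y|^2$, where $\partial_y=y\cdot\nabla$. Fix $y$ and put $\kappa=1-\cos(y\cdot\omega)$. Integration by parts and the identity $\sin^2(y\cdot\omega)=2\kappa-\kappa^2$ give
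$$\Big\|\frac{\partial_y\psi}{2n}+\sin(y\cdot\omega)\psi\Big\|_2^2+\int\kappa^2|\psi|^2=2\int\kappa|\psi|^2-\frac{|y|^2}{4n}+\frac{|y|^2}{2n}\int\kappa|\psi|^2 .$$
As $0\le\kappa\le2$,
$$\frac{|y|^2}{2n}\kappa\le\frac{\kappa^2}2+\frac{|y|^2\min(|y|^2,n)}{n^2}.$$
Put $y=Y$, take expectations, and use $\mathbb E|Y|^2=2d$ and (2.2). The result is
$$\int e\big(\omega,\zeta(\omega)\big)|\psi|^2\,d\omega\le2\Big(\mathcal E-\frac d{4n}\Big)+\frac{C\beta_n}{n^2},\tag{3.4}$$
where $\zeta=-\nabla\psi/(2n\psi)\in\mathbb C^d$ and
$$e(\omega,\zeta)=\mathbb E\Big[|\sin(Y\cdot\omega)-Y\cdot\zeta|^2+\tfrac12(1-\cos Y\cdot\omega)^2\Big].$$
The set $\{\psi=0\}$ can be ignored, because $\nabla\psi=0$ almost everywhere on it.

**Step 3: Cramér's condition at a shifted frequency.** We claim that, for all $\omega\in\mathbb R^d$ and $\zeta\in\mathbb C^d$,
$$|\omega-\zeta|^2\mathbf 1_{\{|\omega|\le3\}}+\mathbf 1_{\{|\omega|\ge2\}}\le CN\,e(\omega,\zeta).\tag{3.5}$$
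Since $e(\omega,\zeta)=e(\omega,\operatorname{Re}\zeta)+2|\operatorname{Im}\zeta|^2$, we may assume that $\zeta$ is real.

If $|\zeta|\ge1$, then $e(\omega,\zeta)\ge(\sqrt2|\zeta|-1)^2\ge c|\zeta|^2$. The left side of (3.5) is at most $17|\zeta|^2$, so the claim holds.

Now let $|\zeta|\le1$. On $[-\pi,\pi]$ we have $|x-\sin x|\le C(1-\cos x)$. By periodicity, for all real $x,z$,
$$1-\cos(x-z)\le C(1-\cos x)^2+(\sin x-z)^2 .$$
Hence, by (2.3),
$$e(\omega,\zeta)\ge c\,m(\omega-\zeta)\ge \frac cN\min(1,|\omega-\zeta|^2).$$
If $|\omega|\le3$ then $|\omega-\zeta|\le4$, and if $|\omega|\ge2$ then $|\omega-\zeta|\ge1$. This proves (3.5).

**Step 4: construction of $g$.** By (3.1), (3.4) and (3.5),
$$\int_{|\omega|\le3}\Big|\omega\psi+\frac{\nabla\psi}{2n}\Big|^2+\int_{|\omega|\ge2}|\psi|^2\le CN\Big(D_n-D_{n+1}+\frac{C\beta_n}{n^2}\Big).\tag{3.6}$$
Let $\chi(\omega)=\min(1,(3-|\omega|)_+)$, and let $u_0$ be the real function with Fourier transform $\chi\psi$. The Fourier transform of $\nabla u_0+\frac s{2n}u_0$ is
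$$i\chi\Big(\omega\psi+\frac{\nabla\psi}{2n}\Big)+\frac{i\psi\nabla\chi}{2n}.$$
So $\|u-u_0\|_2^2+\|\nabla u_0+\frac s{2n}u_0\|_2^2$ is at most $C$ times the left side of (3.6). For $g(z)=n^{d/4}u_0(\sqrt n z)/\sqrt{\varphi(z)}$, this sum equals $\|f_n-g\|_\gamma^2+\frac1n\|\nabla g\|_\gamma^2$. ∎

## 4. An exchange identity and the proof of Theorem 3

Bonis [8] estimated scores using exchangeable pairs, and Bessel's inequality is used for the same purpose in [11]. Both work with Gaussian smoothing. Working with the square root of the density allows an arbitrary smoothing variable.

Let $V$ be independent of $(X_i,X_i')_{i\le k}$, with finite Fisher information and a smooth positive density $q=v^2$. Put $W=S_k+V$ and $\xi=-\rho_V$. Define $L_i$ and $R_i$ by
$$L_i=\frac{v(V-Y_i)}{v(V)}-1=\tfrac12Y_i\cdot\xi+R_i .$$
Thus $R_i$ is a first-order Taylor remainder of $v$, divided by $v(V)$.

**Lemma 6.** If $\phi(X)$ is integrable and centered, then
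$$\mathbb E[\phi(X_i)\mid W]=\mathbb E\big[(\phi(X_i')-\phi(X_i))L_i\mid W\big].\tag{4.1}$$
Moreover,
$$\mathbb E\big|\mathbb E[S_k/k-\xi\mid W]\big|^2\le2\,\mathbb ER_1^2+\tfrac1k\,\mathbb E\big[|Y_1|^2L_1^2\big].\tag{4.2}$$

*Proof.* For bounded $F$,
$$\mathbb E\big[(\phi(X_i')-\phi(X_i))(1+L_i)F(W)\big]=\mathbb E\Big[(\phi(X_i')-\phi(X_i))\int F(w)\,v(w-S_k)\,v(w-S_k-Y_i)\,dw\Big].$$
The integral is bounded, and it is symmetric under exchanging $X_i$ and $X_i'$. So the expectation vanishes, which gives (4.1).

Taking $\phi(x)=x$, we may replace $S_k/k$ in (4.2) by $\frac1k\sum Y_iL_i$. Given $V$, the vectors $Y_iL_i$ are i.i.d. with mean $\xi+\mathbb E[Y_1R_1\mid V]$. Separating the conditional mean from the conditional variance and using (2.1) gives (4.2). ∎

**Proof of Theorem 3.** Put $b=\mathbb E\langle JX,X\rangle^2$, which we may assume finite. The Fisher matrix of $X^t$ is at most $e^{2t}J$, and $I$ is weakly lower semicontinuous. We may therefore assume that $X$ has an independent Gaussian component. All densities below are then smooth and positive, and their logarithmic derivatives have all moments.

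By the Cramér–Rao inequality, $J\succeq\mathrm{Id}$. The score of $S_j$ is the conditional expectation of the average of $j$ independent scores, so its Fisher matrix is at most $J/j$. In particular $I(Z_n)\le\operatorname{tr}J\le b$, which settles $n\le22$.

Let $n\ge23$. Split the summands into three blocks of sizes $k,k_1,k_2\ge\lfloor n/3\rfloor$. Let $V_1,V_2$ be the sums of the last two blocks, and $V=V_1+V_2$. Then $W=S_n$, and the left side of (4.2) equals $I(Z_n)/n$.

Fix $y$, and put $\rho=(\partial_yq/q)(V)$ and $a=(\partial_y^2q/q)(V)$. Then $a=\mathbb E[(y\cdot\rho_{V_1})(y\cdot\rho_{V_2})\mid V]$, so $\mathbb Ea^2\le\langle Jy,y\rangle^2/(k_1k_2)$. Integration by parts gives $\mathbb Ea\rho^2=\frac23\mathbb E\rho^4$ (compare [13]). Therefore
$$\|\partial_y^2v\|_2^2=\mathbb E\big(\tfrac12a-\tfrac14\rho^2\big)^2=\tfrac14\mathbb Ea^2-\tfrac5{48}\mathbb E\rho^4\le\frac{\langle Jy,y\rangle^2}{4k_1k_2},\qquad \|\partial_yv\|_2^2\le\frac{\langle Jy,y\rangle}{4(k_1+k_2)}.$$
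By Taylor's formula in $L^2(dx)$,
$$\mathbb E[R_1^2\mid Y_1=y]\le\tfrac14\|\partial_y^2v\|_2^2,\qquad \mathbb E[L_1^2\mid Y_1=y]\le\|\partial_yv\|_2^2.$$
Expanding the square shows that $\mathbb E\langle JY,Y\rangle^2\le8b$. Hence (4.2) gives
$$I(Z_n)\le nb\Big(\frac1{k_1k_2}+\frac2{k(k_1+k_2)}\Big)\le\frac{18nb}{(n-2)^2}\le\frac{22b}n.\qquad∎$$

**Gaussian smoothing.** Suppose that $V$ has an independent $\mathcal N(0,\tau\,\mathrm{Id})$ component. Then $(\partial_y^jq/q)(V)$ is $(|y|/\sqrt\tau)^j$ times a conditional expectation of a Hermite polynomial in one standard normal variable. Hölder's inequality gives $\|\partial_y^jv\|_2\le C(|y|/\sqrt\tau)^j$ for $j\le3$.

Let $R_1^{\rm odd}$ be the odd part of $R_1$ as a function of $Y_1$, and put $\alpha=|Y_1|^2/\tau$. Taylor's formula gives the following bounds, where $\mathbb E_V$ averages over $V$ only:
$$\mathbb E_VL_1^2\le C\min(1,\alpha),\qquad \mathbb E_VR_1^2\le C\min(\alpha,\alpha^2),\qquad \mathbb E_V(R_1^{\rm odd})^2\le C\min(\alpha^2,\alpha^3).\tag{4.3}$$

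**Corollary 7.** For every isotropic $X$ and every $t>0$,
$$I(Z_n^t)\le \frac{C\beta_n}{nt^2},\qquad D(Z_n^t)\le \frac{C\beta_n}{nt}.$$

*Proof.* Let $t\le1$ and $\tau=n(e^{2t}-1)\in[2nt,7n]$. Take $k=n$ and $V=\sqrt\tau\,G$. Then $Z_n^t=W/\sqrt{n+\tau}$ and $S_n=W-\tau\xi$, so
$$\mathbb E[S_n/n-\xi\mid W]=\Big(1+\frac\tau n\Big)\Big(\rho_W+\frac W{n+\tau}\Big).$$
Thus $I(Z_n^t)$ is at most $n$ times the left side of (4.2). By (4.3) and (2.2), it is at most $Cn\beta_n/\tau^2\le C\beta_n/(nt^2)$. The case $t\ge1$ and the entropy bound follow from (2.5). ∎

## 5. Removing the smoothing

Assume $D_1<\infty$, and put
$$\varepsilon_j(\Lambda)=\int_{\{\log f_j^2>\Lambda\}}f_j^2\log f_j^2\,d\gamma .$$

**Lemma 8.** For $\Lambda\ge1$ and $t=\Lambda/j$,
$$\sqrt{D_j}\le\sqrt{D(Z_j^t)}+C\sqrt{\Lambda\delta_j+\varepsilon_j(\Lambda)}.$$

*Proof.* The function $\Theta(a)=\Phi(a^2)^{1/2}$ is comparable to $|a-1|\sqrt{\log(e+a)}$ on $[0,\infty)$. Hence
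$$|\Theta'(a)|=\frac{2a|\log a|}{\Theta(a)}\le C\sqrt{\log(e+a)}.$$
Also $\Theta$ increases on $[1,\infty)$. So for functions $a,b\ge0$ with $a\le e^{\Lambda/2}$,
$$\mathcal D(a^2)^{1/2}\le\mathcal D(b^2)^{1/2}+C\sqrt\Lambda\,\|a-b\|_\gamma.\tag{5.1}$$

Write $f=f_j$ and $\varepsilon=\varepsilon_j(\Lambda)$. Let $g\in H^1(\gamma)$, and let $\tilde f,\tilde g$ be $f,g$ clipped to $[0,e^{\Lambda/2}]$. Then
$$\begin{aligned}
\mathcal D(f^2)^{1/2}&\le\mathcal D(\tilde f^2)^{1/2}+\sqrt\varepsilon,\\
\mathcal D(\tilde f^2)^{1/2}&\le\mathcal D(\tilde g^2)^{1/2}+C\sqrt\Lambda\,\|f-g\|_\gamma,\\
\mathcal D(\tilde g^2)^{1/2}&\le\mathcal D(P_t(\tilde g^2))^{1/2}+2\sqrt t\,\|\nabla g\|_\gamma,\\
\mathcal D(P_t(\tilde g^2))^{1/2}&\le\mathcal D(P_t(f^2))^{1/2}+C\sqrt\Lambda\,\|\tilde g-f\|_\gamma .
\end{aligned}$$
The first line uses $\Phi(x)\le x\log x$ for $x\ge1$. The second is (5.1), and the third follows from (2.5). The fourth uses (5.1) and
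$$\Big|\sqrt{P_t(\tilde g^2)}-\sqrt{P_t(f^2)}\Big|^2\le P_t\big((\tilde g-f)^2\big).$$
Finally, $\|\tilde g-f\|_\gamma\le\|g-f\|_\gamma+\sqrt{\varepsilon/\Lambda}$. Add the four lines and take the infimum over $g$. ∎

The next lemma uses the binomial decomposition of [5]. It also uses a theorem of Bobkov and Chistyakov [4]: if a density on $\mathbb R^d$ is bounded by $M$, then its $k$-fold convolution is bounded by $(e/k)^{d/2}M$.

**Lemma 9.** Let $j\ge2$ and $A=D_1$. If $j\ge24ND_1$, one may instead take $A=d\log N$. There is an absolute constant $C_0\ge8$ such that, for $\Lambda\ge C_0(d+A)$,
$$\varepsilon_j(\Lambda)\le C\Big(\frac{d^3}{\Lambda^2}+\mathbb E[|X|^2;|X|^2>j]+(d+D_1)e^{-cj}\Big).$$

*Proof.* Let $p_j$ be the Lebesgue density of $Z_j$, and define the convex functional $\Gamma(q)=\int q\,(\log q-\Lambda/8)_+$. We have $x\mathbf 1_{\{x>\Lambda\}}\le2(x-\Lambda/2)_+$ and $\frac d2\log2\pi\le\Lambda/4$. Therefore
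$$\varepsilon_j(\Lambda)\le2\Gamma(p_j)+\mathbb E(|Z_j|^2-\Lambda/4)_+ .$$

*The second term.* Truncate at level $j$. This term is at most $C\Lambda^{-2}\mathbb E|Z_j^\flat|^6+2\mathbb E|X^\sharp|^2$. For independent centered vectors $\eta_i$ in a Hilbert space, Rosenthal's inequality [16] states
$$\mathbb E\Big|\sum\eta_i\Big|^6\le C\Big(\sum\mathbb E|\eta_i|^2\Big)^3+C\sum\mathbb E|\eta_i|^6 .$$
The summands of $Z_j^\flat$ have norm at most $2$, so $\mathbb E|Z_j^\flat|^6\le Cd^3$. With (2.4), this gives the required bound.

*The first term.* Let $p=p_1$. Since $\varphi\le1$, we have $\mathbb E\log_+p(X)\le D_1+1$. So the set $\{p\le e^{2D_1+2}\}$ has $\mu$-measure at least $\frac12$. Let $\pi_0$ be the normalized restriction of $p$ to this set, and put $\pi_1=2p-\pi_0$. These are probability densities bounded by $2p$, and
$$p=\tfrac12(\pi_0+\pi_1),\qquad \pi_0\le2e^{2D_1+2},\qquad \int\pi_i\log_+\pi_i\le2D_1+4 .$$

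Generate each of the first $k=\lceil j/2\rceil$ summands by choosing a fair label $i\in\{0,1\}$ and sampling from $\pi_i$. By convexity, $\Gamma(p_j)$ is at most the average of $\Gamma$ over the conditional densities of $Z_j$ given the labels.

Each conditional density is a mixture of translates of $j^{d/2}\pi_i(\sqrt j\,\cdot)$. So its $\Gamma$-value is at most $\frac d2\log j+2D_1+4$. The probability of fewer than $k/4$ zero labels is at most $e^{-k/8}$. Such labelings contribute at most $C(d+D_1)e^{-cj}$.

For every other labeling, [4] shows that $S_k/\sqrt j$ has a conditional density $q\le e^{Cd+2D_1}$. The conditional density of $Z_j$ is $q*\nu$, where $\nu$ is the law of $(S_j-S_k)/\sqrt j$. Clearly $\|q*\nu\|_2^2\le\|q\|_\infty$. By (2.3), $|\hat\nu(\omega)|^2\le\exp(-\min(j,|\omega|^2)/(12N))$, so Plancherel's theorem also gives
$$\|q*\nu\|_2^2\le N^{d/2}+e^{-j/(12N)}\|q\|_\infty .$$
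With either choice of $A$, therefore, $\|q*\nu\|_2^2\le e^{C(d+A)}$. If $C_0$ is large enough,
$$\Gamma(q*\nu)\le e^{-\Lambda/8}\|q*\nu\|_2^2\le e^{-\Lambda/16}\le C\Lambda^{-2}.\qquad∎$$

## 6. Proof of Theorem 1

Let $A=D_1$ for the first assertion and $A=d\log N$ for the second. Put $M=\beta_n+A^2$.

If $n<\max(d,4)$, then $n\le C\beta_n/n$ by (2.2). The first assertion follows from $D_n\le D_1\le n+D_1^2/n$. The second follows because then $D_1\le n$.

Now let $n\ge\max(d,4)$, so that $d+A\le3\sqrt M$. Let $n/2\le j<n$ and $\Lambda\ge3C_0\sqrt M$. Lemma 9 gives $\varepsilon_j(\Lambda)\le C(M/\Lambda+M/n)$. For the second assertion, the exponential term is bounded using $D_1\le n$. By Lemma 8 and Corollary 7,
$$D_j\le C\Big(\frac M\Lambda+\Lambda\delta_j+\frac Mn\Big).$$
Since $\delta_j\le1$, we may take $\Lambda=3C_0\sqrt{M/\delta_j}$, or let $\Lambda\to\infty$ if $\delta_j=0$. This gives $D_j^2\le CM\delta_j+CM^2/n^2$. Proposition 5 now yields
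$$D_j^2\le K\Big(D_j-D_{j+1}+\frac K{n^2}\Big)\qquad(n/2\le j<n),\tag{6.1}$$
where $K=CNM$ with a sufficiently large $C$.

Put $E_j=D_j+K(n-j)/n^2$. Then (6.1) says that $E_j-E_{j+1}\ge D_j^2/K$, so $E_j$ is nonincreasing. Suppose $D_n>K/n$, since otherwise we are done. Then $E_j\ge D_n>K/n$, while $E_j-D_j\le K/(2n)$. Hence $D_j\ge E_j/2$, and
$$\frac1{E_{j+1}}-\frac1{E_j}\ge\frac{E_j-E_{j+1}}{E_j^2}\ge\frac1{4K}.$$
There are $\lfloor n/2\rfloor\ge n/3$ values of $j$. Summing over them gives $D_n=E_n\le12K/n$. ∎

## 7. Proof of Theorem 2

In this section constants may depend on $\sup N$. Note that $d^2\le\beta=o(n)$. Norms of matrices are Hilbert–Schmidt norms.

### The smoothed sum

We first show that, for fixed $t>0$ and any integers $j=j(n)\in[n/2,n]$,
$$I(Z_j^t)=e^{-6t}\frac{\|T\|^2}{2j}+o\Big(\frac\beta n\Big).\tag{7.1}$$
In the proof of (7.1) only, constants may also depend on $t$.

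The vector $X^t$ has third-moment tensor $e^{-3t}T$ and fourth moment at most $C\beta$. Also $\mathbb E[|X^t|^4\min(1,|X^t|^2/n)]=o(\beta)$, because $\mathbb E|G|^6/n\le Cd^3/n=o(\beta)$. So we may rename $X^t$ as $X$ and $j$ as $n$. We must prove $I(Z_n)=\|T\|^2/(2n)+o(\beta/n)$ when $X$ has a Gaussian component of fixed size.

Write $Tx=\mathbb E[XX^T(X\cdot x)]$ and $T(x,y)=(Tx)y$. The matrix $TX$ is the orthogonal projection of $XX^T-\mathrm{Id}$ onto linear functions of $X$. Hence
$$\Psi(X)=XX^T-\mathrm{Id}-TX$$
is centered and uncorrelated with $X$, and $\|T\|^2+\mathbb E\|\Psi(X)\|^2\le C\beta$.

Split the summands into three blocks of sizes at least $\lfloor n/3\rfloor$, the first being $X_1,\dots,X_k$. Let $M_a$ be the average of block $a$, and let $\xi_a$ be minus the score of its sum. Their second-moment matrices are at most $(C/n)\mathrm{Id}$. Each block sum satisfies (4.3) with $\tau$ of order $n$.

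Write $U\approx U'$ if $\mathbb E|\mathbb E[U-U'\mid S_n]|^2=o(\beta/n^2)$. We have
$$I(Z_n)=n\,\mathbb E\big|\mathbb E[M_1-\xi_2\mid S_n]\big|^2.\tag{7.2}$$

**(i)** Apply (4.1) with $\phi(x)=x$ and $V$ the sum of block 2. It gives
$$M_1\approx\frac1{2k}\sum Y_iY_i^T\xi_2+\frac1k\sum Y_iR_i .$$
Since $Y_1$ is symmetric, $\mathbb E[Y_1R_1\mid V]=\mathbb E[Y_1R_1^{\rm odd}\mid V]$. By (2.1) and (4.3), the last average has mean square at most
$$2\mathbb E(R_1^{\rm odd})^2+\tfrac1k\mathbb E[|Y_1|^2R_1^2]\le Cn^{-2}\,\mathbb E\big[|Y|^4\min(1,|Y|^2/n)\big]=o(\beta/n^2).$$
Averaging over $X_i'$ replaces $Y_iY_i^T$ by $\mathrm{Id}+X_iX_i^T$. Thus
$$M_1-\xi_2\approx\tfrac12T(M_1,\xi_2)+\frac1{2k}\sum\Psi(X_i)\xi_2 .$$

**(ii)** The last term is $\approx0$. To see this, apply (4.1) with $\phi=\Psi$ and $V$ the sum of block 3. Since block 2 is independent of the other blocks, we may replace $\Psi(X_i)$ by $\Delta_iL_i$, where $\Delta_i=\Psi(X_i')-\Psi(X_i)$. As $\Delta_1$ is uncorrelated with $Y_1$, we have $\mathbb E[\Delta_1L_1\mid V]=\mathbb E[\Delta_1R_1\mid V]$. Therefore
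$$\mathbb E\Big|\frac1k\sum\Delta_iL_i\xi_2\Big|^2\le\frac Cn\Big(\mathbb E\|\Delta_1\|^2\,\mathbb ER_1^2+\frac1k\mathbb E\big[\|\Delta_1\|^2L_1^2\big]\Big).$$
The first product in the parentheses is $O(\beta^2/n^2)=o(\beta/n)$. Also $\|\Delta_1\|^2\le C(|X_1|^4+|X_1'|^4+\beta|Y_1|^2)$, so (4.3) gives
$$\mathbb E\big[\|\Delta_1\|^2L_1^2\big]\le o(\beta)+C\beta^2/n=o(\beta).$$
The whole expression is therefore $o(\beta/n^2)$.

**(iii)** We have $T(M_1,\xi_2)\approx T(M_1,M_2)$. Indeed, let $W'$ be the sum of blocks 2 and 3. By Theorem 3, $F=\mathbb E[\xi_2-M_2\mid W']$ has mean square $O(\beta/n^2)$. It is independent of block 1, so
$$\mathbb E|T(M_1,F)|^2\le \frac Cn\|T\|^2\,\mathbb E|F|^2=o(\beta/n^2).$$

**(iv)** By symmetry, $T(M_1,M_2)$ has the same conditional expectation given $S_n$ as
$$U=\frac{\sum_{i\ne l}T(X_i,X_l)}{n(n-1)}=\frac{T(S_n,S_n)-\sum_iT(X_i,X_i)}{n(n-1)}.$$
The first expression gives $\mathbb E|U|^2=2\|T\|^2/(n(n-1))$. The second gives
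$$\mathbb E\big|U-\mathbb E[U\mid S_n]\big|^2\le Cn^{-3}\|T\|^2\beta=o(\beta/n^2).$$

By (i)–(iv), $\mathbb E[M_1-\xi_2\mid S_n]$ differs from $U/2$ by $o(\sqrt\beta/n)$ in $L^2$. With (7.2), this proves (7.1).

Corollary 7 allows us to integrate (7.1) in $t$ by dominated convergence. For fixed $t>0$ we obtain
$$D(Z_j^t)=e^{-6t}\frac{\|T\|^2}{12j}+o\Big(\frac\beta n\Big).\tag{7.3}$$

### The original sum

The lower bound follows from $D_n\ge D(Z_n^t)$, (7.3) and $\|T\|^2\le\beta$, on letting $t\to0$.

For the upper bound, the second assertion of Theorem 1 gives $D_j\le C\beta/n$ for $n/2\le j\le n$ and large $n$. Fix $0<t<\eta<\frac12$. Summing Proposition 5 over $(1-\eta)n\le j<n$, we find $j$ in this range with
$$\delta_j\le \frac{C\beta}{\eta n^2}.$$
Since every $\delta_i$ is nonnegative, Proposition 5 also gives $D_n\le D_j+C\eta\beta/n$.

As $d+D_1=o(n)$, Lemma 9 applies with $\Lambda=jt$ for large $n$. By the hypotheses, it gives $\varepsilon_j(jt)=o(\beta/n)$. Lemma 8 and (7.3) now yield
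$$\limsup_{n\to\infty}\frac n\beta\Big(D_n-\frac{\|T\|^2}{12n}\Big)\le C\big(\eta+\sqrt{t/\eta}\big).$$
Let $t\to0$ and then $\eta\to0$. ∎

## 8. Proof of Theorem 4

The upper bound is Theorem 1. The lower bound comes from two examples.

### The term $KB$

Put $\sigma^2=2/K\le\frac12$ and $b=B/(4d)\ge d$. Let $X$ have i.i.d. coordinates distributed as
$$\sigma G_1+\sqrt{(1-\sigma^2)b}\,(\Pi-1/b),$$
where $G_1$ is standard normal and $\Pi$ is an independent Poisson variable with mean $1/b$. Then
$$N\le(1-e^{-\sigma^2})^{-1}\le K,\qquad \mathbb E|X|^4\le d(d+2)+db\le B,\qquad D(X)\le d\log(1/\sigma)\le\Delta .$$

Take $n=\lceil b/\sigma^2\rceil$. A coordinate of $Z_n$ is $\sigma G_1$ plus an independent centered lattice variable of span $2\pi/\omega$, where $2\pi\le\sigma\omega\le4\pi$. Its characteristic function $\phi$ satisfies
$$|\phi(\omega)|=e^{-\sigma^2\omega^2/2}\ge e^{-8\pi^2},\qquad e^{-\omega^2/2}\le\tfrac12|\phi(\omega)|.$$
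So each coordinate is at total variation distance at least $c$ from the normal law. Pinsker's inequality and additivity give $D_n\ge cd$. Hence $nD_n\ge cKB$.

This example also shows three further things.

1. For $d=1$ we have $e^{2D(X)}\le K$. So the exponent $2$ in the second consequence of Theorem 1 is optimal.
2. Theorem 3 is sharp. Indeed $J\preceq\sigma^{-2}\mathrm{Id}$ and $\phi'(\omega)=-\sigma^2\omega\phi(\omega)$. Testing the relative score against $e^{i\omega x}$ gives $I(Z_n)\ge d\,|\omega\phi(\omega)+\phi'(\omega)|^2\ge cd/\sigma^2$. Thus $nI(Z_n)\ge c\,\mathbb E\langle JX,X\rangle^2$.
3. Take $\sigma^2=\frac12$ and any $n\ge b$, and put $\lambda=n/b$ and $\theta=(2\lambda)^{-1/2}$. Then $|\phi(1)|\ge e^{-1/2}$, and $\arg\phi(1)=\lambda(\sin\theta-\theta)$ is of order $\lambda^{-1/2}$. Pinsker's inequality gives $D_n\ge cB/n$ for **all** $n\ge b$. So the condition $\mathbb E|X|^4=o(n)$ for convergence cannot be relaxed.

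### The term $K\Delta^2$

There is $c_0\in(0,\frac12)$ such that, for all large $\ell$, some $a_1,\dots,a_\ell\in[0,1]$ satisfy
$$\Big|\frac1\ell\sum_i\cos(\omega a_i)\Big|\le1-c_0\qquad\text{for }\tfrac14\le|\omega|\le e^{c_0\ell}.$$
Indeed, choose the $a_i$ independent and uniform. The average is $1$-Lipschitz in $\omega$ and has mean $\sin\omega/\omega$. Apply Hoeffding's inequality on a grid of small constant mesh.

Take $\ell=\lfloor\Delta\rfloor$, $\sigma=e^{-c_0\ell}$ and $\kappa=c_1K\ge2$, with $c_1$ a small absolute constant. Let $X^0$ take each value $\pm a_i$ with probability $1/(2\kappa\ell)$, and otherwise be a fair sign. Let the first coordinate of $X$ be $(X^0+\sigma G_1)/s$, where $s^2\in[\frac12,2]$ normalizes the variance. Let the other coordinates be independent standard normal variables.

For $|\omega|\ge\frac12$, the characteristic function of the first coordinate has modulus at most $\max(1-c_0/\kappa,e^{-1/2})$. Hence
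$$N\le C\kappa\le K,\qquad \mathbb E|X|^4\le Cd^2\le B,\qquad D(X)\le\log(s/\sigma)\le\Delta .$$

Let $n=\lfloor2\eta\kappa\ell\rfloor$, and let $S_n^0$ be a sum of $n$ independent copies of $X^0$. It is determined by the $2\ell$ counts of the values $\pm a_i$ and by the count of $+1$. Each of the first $2\ell$ counts has mean at most $\eta$. Since the geometric law maximizes entropy for a given mean,
$$H(S_n^0)\le2\ell\big[(1+\eta)\log(1+\eta)-\eta\log\eta\big]+\log(n+1)\le c_0\ell/2,$$
provided $\eta$ is a small absolute constant and $C_1$ is large. Moreover,
$$h(S_n^0+\sigma\sqrt n\,G_1)\le H(S_n^0)+\tfrac12\log(2\pi e\sigma^2n).$$
Therefore $D_n\ge\log(s/\sigma)-H(S_n^0)\ge c_0\ell/4$, and $nD_n\ge cK\Delta^2$. ∎

With $K$ fixed, the second example shows that the condition $D(X)=o(n)$ for convergence cannot be relaxed either.
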